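\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\CP}{\mathbb{CP}_2}
\newcommand{\CPb}{\overline{\mathbb{CP}}_2}
\newcommand{\R}{\mathbb{R}}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\bf #1.}}{\hfill\rule{.5em}{1em}\medskip}

\begin{document}
\sloppy
\title{Yamabe Constants and Surgery on the\\ Complex Projective Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every orientable 4-manifold with $b_2=1$ that arises from $\CP$ by surgeries in codimension $\geq 3$ is shown to have Yamabe invariant $12\sqrt2\pi$. The proof determines the Yamabe constant of $S^2\times\R^2$, and with it the constant in the 4-dimensional surgery formula. It also shows that $S^2\times S^2$ and $\CP\#\CPb$ have strictly larger Yamabe invariant than $\CP$, which disproves a conjecture of LeBrun.
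\end{abstract}

\section{Introduction}

Let $M$ be a smooth compact 4-manifold. Each conformal class $[g]$ on $M$ has a {\em Yamabe constant}
\begin{equation}\label{yc}
Y_{[g]}=\inf_{u\not\equiv 0}\frac{\int (6|du|^2+s\,u^2)\,d\mu}{\left(\int u^4\,d\mu\right)^{1/2}},
\end{equation}
where $s$ and $d\mu$ are the scalar curvature and volume form of $g$. The supremum $Y(M)$ of these numbers is the {\em Yamabe invariant} of $M$. It never exceeds $Y(S^4)=8\sqrt6\pi$. Formula (\ref{yc}) also makes sense on a non-compact manifold, if $u$ is required to have compact support.

Few positive values of this invariant are known. LeBrun \cite{leb} used the perturbed Seiberg-Witten equations to prove that $Y(\CP)=12\sqrt2\pi$, and that only the Fubini-Study conformal class attains this value. Gursky and LeBrun \cite{GL} extended the upper bound to every orientable 4-manifold with $b_2=1$. Using Kobayashi's theorem on connected sums \cite{kob}, they deduced that $Y(\CP)$ is unaltered by 0-surgeries, and more generally by adding summands $S^1\times (S^3/\Gamma)$.

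Positive scalar curvature also survives surgery on circles, and this operation produces a far larger supply of manifolds. We will show that it can be allowed as well.

\begin{main}\label{A}
Let $M$ be a compact connected orientable 4-manifold with $b_2(M)=1$. Suppose that $M$ is obtained by finitely many surgeries in codimension $\geq3$ from $\CP$, or from any other compact 4-manifold $N$ with $Y(N)\geq 12\sqrt2\pi$. Then
$$Y(M)=12\sqrt2\pi .$$
A conformal class attains this value iff it is the pull-back of the Fubini-Study class by a diffeomorphism $M\to\CP$.
\end{main}

The fundamental group of such an $M$ can be any finite cyclic group, any knot group, or the fundamental group of any rational homology 3-sphere (Corollary \ref{groups}). By comparison, the fundamental groups of the examples in \cite{GL} are free products of groups $\mathbb Z\times\Gamma$ with $\Gamma$ finite.

The upper bound and the rigidity assertion in Theorem \ref{A} come from \cite{GL}. What has been missing is the lower bound. Let $H_c$ be the complete simply connected surface of curvature $-c^2$, so that $H_0=\R^2$. Let $Y_c$ be the Yamabe constant of the product of $H_c$ with the unit 2-sphere. Ammann, Dahl and Humbert \cite{adh1,adh2} proved that a surgery in codimension $\geq 3$ can lower the Yamabe invariant of a 4-manifold only as far as
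$$\Lambda=\inf_{c\in[0,1]}Y_c .$$
To exploit this, one needs $\Lambda\geq 12\sqrt2\pi\approx 53.3$. Isoperimetric comparisons have given $\Lambda>38.9$ \cite{PR,adh4} and, more recently, a lower bound of about $44$ \cite{RV}.

Akutagawa, Florit and Petean \cite{afp} proposed that $Y_0$ should be attained by a function on the Euclidean factor. They expressed the resulting value in terms of the Gagliardo-Nirenberg constant
$$K=\sup_{f\in L^2_1(\R^2)-0}\frac{\|f\|_4^4}{\|df\|_2^2\,\|f\|_2^2}.$$
It was then suggested in \cite{adh1} that the corresponding symmetry holds for the other values of $c$, and that $\Lambda=Y_0$; see also \cite{HP}. We prove all of these statements.

\begin{main}\label{B}
For each $c\in[0,1)$, the constant $Y_c$ is attained by a radial function on $H_c$. Moreover, $Y_c$ is strictly increasing in $c$, and
$$\Lambda=Y_0=\sqrt{192\pi/K}\geq18\pi>12\sqrt2\pi .$$
\end{main}

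The known numerical value of $K$ gives $\Lambda\approx 59.40$ \cite{wein,afp}, but no numerical computation enters our proofs.

The symmetry is proved in \S\ref{sym} by a variant of Obata's argument \cite{obata}. Integral identities of this kind were used by Dolbeault, Esteban and Loss \cite{del} to prove symmetry on cylinders, where the symmetric solution is explicit. Here it is not explicit, and the metric it defines is not Einstein, so Obata's integrand has no sign. We correct the integrand by a divergence built from the trace-free Ricci tensor of that metric. The correction succeeds because of a two-sided bound on this tensor, which is established in \S\ref{rad}.

In \cite[\S4]{leb}, LeBrun conjectured that $Y(\CP\#k\CPb)=Y(\CP)$ for every $k$. Theorem \ref{B} shows that this fails for $k=1$.

\begin{main}\label{C}
Both $S^2\times S^2$ and $\CP\#\CPb$ have Yamabe invariant at least $\Lambda$. In particular, both have larger Yamabe invariant than $\CP$.
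\end{main}

\section{The Radial Estimate}\label{rad}

Fix $c\in[0,1)$, and put $a=(1-c^2)/3>0$. In polar coordinates the metric of $H_c$ is $dr^2+\sigma^2d\theta^2$, where $\sigma=c^{-1}\sinh cr$, or $\sigma=r$ if $c=0$. Primes denote $r$-derivatives. The function $z=\sigma'/\sigma$ satisfies
$$z>c,\qquad z'=c^2-z^2,\qquad \lim_{r\to\infty}z=c.$$
The product metric $g$ on $X=S^2\times H_c$ has scalar curvature $6a$. Thus, with $\Delta=d^*d$, the metric $u^2g$ has scalar curvature $6$ iff
\begin{equation}\label{yam}
\Delta u+au=u^3 .
\end{equation}

Restricting (\ref{yc}) to functions on $H_c$ gives the constant
$$Z_c=12\sqrt\pi\inf_{f\in L^2_1(H_c)-0}\frac{\|df\|_2^2+a\|f\|_2^2}{\|f\|_4^2}\ \geq\ Y_c .$$
By Schwarz symmetrization \cite{baer}, it suffices to consider non-negative, non-increasing functions of $r$. These satisfy $f(r)^2\leq\|f\|_2^2/V(r)$, where $V(r)$ is the area of the disk of radius $r$. By Rellich's theorem, an $L^2_1$-bounded sequence of such functions is therefore precompact in $L^4$. Hence $Z_c$ is attained by a smooth positive non-increasing function $Q(r)$ which tends to $0$. We scale $Q$ so that it solves (\ref{yam}).

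If $Q'$ vanished at some $r>0$, then so would $Q''$, and ODE uniqueness would force $Q\equiv\sqrt a$. So $q=-Q'/Q$ is positive for $r>0$. It satisfies
\begin{equation}\label{ric}
q'=q^2-zq-a+Q^2 .
\end{equation}
Let $\lambda$ be the positive root of $\lambda^2-c\lambda-a=0$, and note that $\lambda>c$. Fix $\epsilon>0$. If $q\geq\lambda+\epsilon$ at a sufficiently large $r$, then (\ref{ric}) makes $q$ blow up in finite time. If $q\leq\lambda-\epsilon$ at a sufficiently large $r$, then (\ref{ric}) makes $q$ become negative. Thus
\begin{equation}\label{lim}
\lim_{r\to\infty}q=\lambda,\qquad\mbox{and hence}\qquad \sigma Q\to0\ \mbox{ exponentially.}
\end{equation}

The trace-free Ricci tensor $\hat{\mathcal E}$ of $\hat g=Q^2g$ is the trace-free part of $\mathrm{Ric}_g+2Q\nabla^2(Q^{-1})$. Relative to $g$, the latter tensor has eigenvalues
$$2(q'+q^2)-c^2,\qquad 2qz-c^2,\qquad 1,\qquad 1$$
in the directions $\partial_r$, $\partial_\theta$ and $TS^2$. Let $E$ and $B$ be the eigenvalues of $\hat{\mathcal E}$, relative to $g$, on $\partial_r$ and on $TS^2$. If we set
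$$P=qz-c^2,\qquad T=2(q'+q^2-qz),$$
then
\begin{equation}\label{alg}
E=\tfrac34T+P-\tfrac32a,\qquad B=\tfrac12T-E,\qquad E+3B=3a-2P .
\end{equation}
All four are smooth even functions of $r$, and $T(0)=0$. By (\ref{ric}),
$$E=3q^2-2qz+\tfrac32Q^2-1 .$$
Differentiating $P$, then this expression for $E$, and then the first relation in (\ref{alg}), we obtain
\begin{align}
P'&=\tfrac12zT-qP,\label{dP}\\
E'&=2qE-zT,\label{dE}\\
T'&=2(q-z)T+4q(P-a).\label{dT}
\end{align}
Since $T=2(E+B)$, equation (\ref{dE}) can also be written as
\begin{equation}\label{bia}
E'+2(z-q)E+2zB=0 .
\end{equation}
Finally, (\ref{ric}) and (\ref{lim}) show that $P$, $T$, $B$ and $E$ are bounded, and that
\begin{equation}\label{Elim}
\lim_{r\to\infty}E=c(\lambda-c)=ca/\lambda<a .
\end{equation}

\begin{prop}\label{key}
For all $r\geq0$ one has $0<E<a$.
\end{prop}
\begin{proof}
The function $J=\sigma^2Q^2T$ vanishes at $0$ and tends to $0$ at infinity. By (\ref{dT}),
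$$J'=4\sigma^2Q^2q\,(P-a).$$
If $J$ were not positive on $(0,\infty)$, it would attain a non-positive minimum at some $r>0$. At that point $P=a$ and $T\leq0$, so (\ref{dP}) would give
$$J''=4\sigma^2Q^2q\left(\tfrac12zT-qa\right)<0,$$
which is impossible at a minimum. Hence $T>0$ for $r>0$. Now (\ref{dE}) says that $(Q^2E)'=-zQ^2T<0$, and $Q^2E\to0$ at infinity. Therefore $E>0$.

Next suppose that $E\geq a$ somewhere. By (\ref{Elim}), $E$ then attains a maximum $\geq a$. If this occurs at some $r>0$, then $zT=2qE$ there. At that point, (\ref{dT}) and (\ref{alg}) give
$$zT'=4q(q-z)E+4qz\left(E-\tfrac34T+\tfrac12a\right)=-2q^2E+2qza .$$
Since $2q'=T-2q^2+2qz$, it follows that
$$E''=2q'E-z'T-zT'=TE+(z^2-c^2)T+2qz(E-a)>0,$$
a contradiction.

The maximum must therefore be $e=E(0)\geq a$. Write $q=q_1r+O(r^3)$ and $T=tr^2+O(r^4)$. By (\ref{alg}) we have $P(0)=e+\frac32a$, so $q_1=P(0)+c^2>0$. Equation (\ref{dT}) yields $t=q_1(e+\frac12a)$, and then (\ref{dE}) yields
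$$E'=q_1\left(e-\tfrac12a\right)r+O(r^3).$$
So $E$ increases near $r=0$, which is again a contradiction.
\end{proof}

The positivity of $E$ also controls the dependence of $Z_c$ on $c$.

\begin{prop}\label{mono}
The function $c\mapsto Z_c$ is strictly increasing on $[0,1)$, and
$$18\pi\leq\sqrt{192\pi/K}=Z_0\leq Z_c<8\sqrt6\pi .$$
\end{prop}
\begin{proof}
For $c>0$, rescaling $H_c$ to $H_1$ gives $Z_c=12\sqrt\pi\inf_fF_c(f)$, where
$$F_c(f)=\frac{c\,\|df\|_2^2+\frac13(c^{-1}-c)\|f\|_2^2}{\|f\|_4^2}$$
and the norms are taken on $H_1$. So $Z_c/c$ is a concave function of $c^{-2}$, and $Z_c$ is continuous on $(0,1)$.

Fix $c\in(0,1)$, and let $f$ be the function on $H_1$ corresponding to $Q$. Then $\partial_cF_c(f)$ is a positive multiple of
$$I=\int_0^\infty\left[(Q')^2-\tfrac13(1+c^2)Q^2\right]\sigma\,dr .$$
Now $2B=1+c^2-(q'+qz+q^2)$, while integration by parts gives $\int(q'+qz)Q^2\sigma\,dr=2\int q^2Q^2\sigma\,dr$. Thus $3I=-2\int BQ^2\sigma\,dr$. On the other hand, (\ref{bia}) says that $(\sigma^2Q^2E)'=-2\sigma\sigma'Q^2B$. Hence
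$$3I=\int_0^\infty\frac{(\sigma^2Q^2E)'}{\sigma'}\,dr=\int_0^\infty\frac{\sigma^2\sigma''}{(\sigma')^2}\,Q^2E\,dr>0,$$
where the boundary terms vanish by (\ref{lim}). Using $f$ as a test function, we see that $Z_b<Z_c$ for all $b$ slightly smaller than $c$. On any compact subinterval of $(0,1)$, the continuous function $Z$ can therefore attain its minimum only at the left endpoint. So $Z$ is strictly increasing on $(0,1)$.

On $\R^2$, optimizing over dilations shows that
$$\inf_f\frac{\|df\|_2^2+a\|f\|_2^2}{\|f\|_4^2}=2\sqrt{a/K}.$$
Taking $a=1/3$ gives $Z_0^2=192\pi/K$. Since $H_c$ satisfies the Euclidean isoperimetric inequality, symmetrizing onto $\R^2$ gives $Z_c\geq\sqrt{1-c^2}\,Z_0$. Letting $c\to0$, we conclude that $Z$ is strictly increasing on $[0,1)$.

The function $f=1/\cosh r$ on $H_1$ has
$$\|df\|_2^2=4\pi/3,\qquad \|f\|_2^2=2\pi,\qquad \|f\|_4^4=2\pi/3 .$$
So $12\sqrt\pi F_c(f)\to8\sqrt6\pi$ as $c\to1$. Strict monotonicity now implies that $Z_c<8\sqrt6\pi$ for every $c<1$.

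The lower bound for $Z_0$ follows from a standard Fourier argument; compare \cite{nas}. Let $\hat f(y)=\int e^{-2\pi ix\cdot y}f(x)\,dx$ and $w=4\pi^2|y|^2+\frac13$, so that $\int_{\R^2}w^{-2}=3/(4\pi)$. The sharp Hausdorff-Young inequality \cite{beck} and H\"older's inequality give
$$\|f\|_4^2\leq\frac4{3\sqrt3}\|\hat f\|_{4/3}^2\leq\frac4{3\sqrt3}\sqrt{\frac3{4\pi}}\int w|\hat f|^2=\frac2{3\sqrt\pi}\left(\|df\|_2^2+\tfrac13\|f\|_2^2\right).$$
Hence $Z_0\geq18\pi$.
\end{proof}

\section{Minimizers and Symmetry}\label{sym}

We keep $c\in[0,1)$ fixed. Call a function $u$ on $X$ {\em admissible} if it is a smooth positive solution of (\ref{yam}) which is independent of $\theta$ and tends uniformly to $0$ as $r\to\infty$. Our aim is to show that $Q$ is the only admissible function.

We first need a minimizer of this type. Existence results of this kind appear in \cite{ruiz,HP}; we include the short proof.

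\begin{lem}\label{exist}
The constant $Y_c$ is attained by an admissible function.
\end{lem}
\begin{proof}
Write $\mathcal D(u)=6\int(|du|^2+au^2)\,d\mu$. The Sobolev inequality and Proposition \ref{mono} give $0<Y_c\leq Z_c<Y(S^4)$. Schwarz symmetrization in each slice $\{x\}\times H_c$ preserves $L^p$ norms and does not increase $\mathcal D$ \cite{baer}. So there is a minimizing sequence $u_j\geq0$, with $\|u_j\|_4=1$, which is independent of $\theta$ and non-increasing in $r$.

The functions $\phi_j(x)=\|u_j(x,\cdot)\|_{L^2(H_c)}$ are bounded in $L^2_1(S^2)$, and hence in $L^4(S^2)$. Since $u_j^2\leq\phi_j^2/V(r)$, we have
\begin{equation}\label{tail}
\int_{r>R}u_j^4\,d\mu\leq\frac1{V(R)}\int_{S^2}\phi_j^4\leq\frac C{V(R)} .
\end{equation}
Pass to a subsequence which converges to some $u$ weakly in $L^2_1$, strongly in $L^2_{\rm loc}$, and almost everywhere. Put $v_j=u_j-u$ and $t=\|u\|_4^4$. Then $\mathcal D(u_j)=\mathcal D(u)+\mathcal D(v_j)+o(1)$, and $\|v_j\|_4^4\to1-t$ by the Brezis-Lieb lemma \cite{BL}.

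For functions supported in a fixed compact set, Aubin's inequality \cite{aubin} states that
$$(Y(S^4)-\epsilon)\|v\|_4^2\leq6\|dv\|_2^2+C_\epsilon\|v\|_2^2 .$$
Applying this to cut-offs of the $v_j$, and using (\ref{tail}), we get $\liminf\mathcal D(v_j)\geq Y(S^4)\sqrt{1-t}$. Hence
$$Y_c\geq Y_c\sqrt t+Y(S^4)\sqrt{1-t},$$
which forces $t=1$. Thus $u$ is a minimizer, and a multiple of it solves (\ref{yam}). It is smooth and positive by the usual regularity theory \cite{aubin}. Its $L^4$ norm on unit balls tends to $0$ at infinity, so Moser iteration shows that it tends uniformly to $0$.
\end{proof}

The next lemma will justify our integrations by parts.

\begin{lem}\label{decay}
If $u$ is admissible, then $h=Q/u$ is bounded between positive constants, and
$$|\nabla h|_g+|\nabla^2h|_g=O(e^{-3r/4}).$$
\end{lem}
\begin{proof}
Put $\beta=2q-z$. As $r\to\infty$, this tends to $2\lambda-c=\sqrt{(4-c^2)/3}$, which lies in $(1,\frac65)$. In particular $2\lambda>1$, so $Q^2=O(e^{-r})$.

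Throughout, we work in a region $r\geq R$ with $R$ large. There the operator $L=\Delta+a-u^2$ obeys the maximum principle for functions tending to $0$. Fix $\epsilon\in(0,\frac12)$ with $\epsilon^2<a$. Then $Le^{-\epsilon r}>0$, so $u=O(e^{-\epsilon r})$.

For any function $\phi$ independent of $\theta$, we have
\begin{equation}\label{conj}
L(Q\phi)=Q\left[-\phi''+\beta\phi'+\Delta_{S^2}\phi+(Q^2-u^2)\phi\right].
\end{equation}
For $\phi=1\pm e^{-\epsilon r}$, the bracket is $\mp\epsilon(\epsilon+\beta)e^{-\epsilon r}+O(e^{-2\epsilon r})$. So $Q(1+e^{-\epsilon r})$ is a subsolution and $Q(1-e^{-\epsilon r})$ is a supersolution. It follows that $v=u/Q$ is bounded between positive constants.

Since $q$ is bounded, interior estimates on unit balls show that each derivative of $u$ or of $Q$ is $O(Q)$. So each derivative of $v$ is bounded. By (\ref{conj}),
\begin{equation}\label{veq}
-v''+\beta v'+\Delta_{S^2}v=f,
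\end{equation}
where $f=(u^2-Q^2)v$ and its derivatives are $O(e^{-r})$.

Let bars denote averages over $S^2$. Since $\bar v'$ is bounded, averaging (\ref{veq}) gives
$$\bar v'(r)=\int_r^\infty\exp\left(-\int_r^\rho\beta\right)\bar f(\rho)\,d\rho=O(e^{-r}).$$
So $\bar v=v_\infty+O(e^{-r})$ for some constant $v_\infty$.

Next let $y(r)=\|v-\bar v\|_{L^2(S^2)}$. The first positive eigenvalue of $S^2$ is $2$, so wherever $y>0$ we have
$$-y''+\beta y'+2y\leq Ce^{-r}.$$
Because $1<\beta<\frac65$, the operator on the left sends $e^{-3r/4}$ to at least $\frac12e^{-3r/4}$, and sends $e^r$ to a positive function. As $y$ is bounded, the maximum principle gives $y\leq C'e^{-3r/4}+\delta e^r$ for every $\delta>0$, with $C'$ independent of $\delta$. Thus $y=O(e^{-3r/4})$.

Interior estimates for $v-v_\infty$, which solves (\ref{veq}), now show that the first two derivatives of $v$ are $O(e^{-3r/4})$. The same then holds for $h=1/v$.
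\end{proof}

\begin{thm}\label{unique}
Every admissible function is equal to $Q$.
\end{thm}
\begin{proof}
Let $u$ be admissible, and let $h=Q/u$. Both $\hat g=Q^2g$ and $\tilde g=u^2g=h^{-2}\hat g$ have constant scalar curvature. Let $\mathcal H$ be the trace-free part of the $\hat g$-Hessian of $h$. The trace-free Ricci tensor of $\tilde g$ is then $\tilde{\mathcal E}=\hat{\mathcal E}+2h^{-1}\mathcal H$. By the Bianchi identity, both $\hat{\mathcal E}$ and $h^{-2}\tilde{\mathcal E}$ are divergence-free with respect to $\hat g$. Since $2h^{-3}\mathcal H=h^{-2}\tilde{\mathcal E}-h^{-2}\hat{\mathcal E}$, we obtain Obata's identity in the form
$$\mathrm{div}\left(h^{-3}\mathcal H(\nabla h,\cdot)\right)=h^{-3}\left(|\mathcal H|^2+\hat{\mathcal E}(\nabla h,\nabla h)\right),$$
where every operation refers to $\hat g$.

Integrate this over $\{r\leq R\}$, and rewrite the result in terms of $g$. In dimension 4, the powers of $Q$ cancel. From now on all norms refer to $g$, and $\xi$ denotes the gradient of $h$ along $S^2$. By Lemma \ref{decay}, the boundary term is $O(\sigma(R)e^{-3R/2})$, and so tends to $0$. Hence
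\begin{equation}\label{ob}
\lim_{R\to\infty}\int_{r\leq R}h^{-3}\left[|\mathcal H|^2+E(h')^2+B|\xi|^2\right]d\mu_g=0 .
\end{equation}

The tensor $\mathcal H$ is the trace-free part of $\nabla^2h+q(dr\otimes dh+dh\otimes dr)$. Its mixed components, in the directions $\partial_r$ and $TS^2$, are therefore given by
$$\eta=\xi'+q\xi .$$
The average of its two diagonal entries along $S^2$ exceeds its diagonal entry along $\partial_\theta$ by
$$D=\tfrac12\,\mathrm{div}_{S^2}\,\xi-zh' .$$
Since $2x^2+y^2\geq\frac23(x-y)^2$ for all real $x$ and $y$, it follows that
\begin{equation}\label{hess}
|\mathcal H|^2\geq\tfrac23D^2+2|\eta|^2 .
\end{equation}

The coefficient $B$ in (\ref{ob}) is negative near $r=0$, so a correction is needed. For any function $\kappa(r)$, direct differentiation gives
\begin{multline}\label{null}
\left(\sigma\kappa h^{-3}|\xi|^2\right)'-\mathrm{div}_{S^2}\left(\sigma\kappa h^{-3}h'\xi\right)\\
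=\sigma h^{-3}\left[\big(\kappa'+(z-q)\kappa\big)|\xi|^2+\kappa\langle\xi,\eta\rangle-2\kappa h'D-2z\kappa(h')^2\right];
\end{multline}
the two terms containing $h^{-4}h'|\xi|^2$ cancel. Since $E>0$ by Proposition \ref{key}, we may choose
$$\kappa=\frac{E}{z+\sqrt{z^2+3E/2}},\qquad\mbox{so that}\qquad E=2z\kappa+\tfrac32\kappa^2 .$$
This function is positive for $r>0$, is bounded, and is smooth up to $r=0$, where it vanishes. By Lemma \ref{decay}, the integral of (\ref{null}) over $S^2\times[0,R]$ therefore tends to $0$ as $R\to\infty$.

Multiply this integral by $2\pi$ and add it to (\ref{ob}). Using (\ref{hess}) and completing squares, we find that
\begin{equation}\label{squares}
\int_Xh^{-3}\left[\tfrac23\left(D-\tfrac32\kappa h'\right)^2+2\left|\eta+\tfrac14\kappa\xi\right|^2+\left(W-\tfrac18\kappa^2\right)|\xi|^2\right]d\mu_g\leq0,
\end{equation}
where $W=B+\kappa'+(z-q)\kappa$.

It remains to compute $W$. Differentiating $E=2z\kappa+\frac32\kappa^2$ and using (\ref{bia}) gives
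$$(2z+3\kappa)\kappa'=-(z-q)(4z+3\kappa)\kappa-2zB+2(z^2-c^2)\kappa .$$
With the last relation in (\ref{alg}), this yields
$$(2z+3\kappa)W=\kappa(3B+2P)=\kappa(3a-E).$$
Now $\kappa(2z+3\kappa)\leq2E$, and $E<a$ by Proposition \ref{key}. Hence, for $r>0$,
$$W-\tfrac18\kappa^2\geq\frac{\kappa\left(3a-\frac54E\right)}{2z+3\kappa}>0 .$$

All three terms in (\ref{squares}) must therefore vanish. The third gives $\xi=0$, so that $D=-zh'$. The first then gives $(z+\frac32\kappa)h'=0$. Thus $h$ is constant, and since $u$ and $Q$ both solve (\ref{yam}), the constant is $1$.
\end{proof}

\section{Yamabe Invariants}

We can now evaluate $\Lambda$.

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{exist} and Theorem \ref{unique}, $Y_c$ is attained by $Q$ when $c<1$. So $Y_c=Z_c$ for these values of $c$. The remaining manifold $S^2\times H_1$ is conformal to the complement of a circle in $S^4$, so $Y_1=Y(S^4)$. All the assertions now follow from Proposition \ref{mono} and the fact that $18^2>2\cdot12^2$.
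\end{proof}

To apply this, we need two published results. The first is the surgery formula of Ammann, Dahl and Humbert \cite[Corollary 1.4]{adh1}. The constant in that paper is defined by a different infimum, but in dimension 4 it may be replaced by $\inf_cY_c$; see \cite{adh2} and \cite[\S3]{adh3}.

\begin{thm}[Ammann-Dahl-Humbert]\label{surg}
If $M$ is obtained from a compact 4-manifold $N$ by a surgery in codimension $\geq3$, then $Y(M)\geq\min\{Y(N),\Lambda\}$.
\end{thm}

The second is the upper bound from \cite[\S5]{GL}.

\begin{thm}[Gursky-LeBrun]\label{upper}
Let $M$ be a compact connected oriented 4-manifold with $b_-=0$. Let $\zeta\in H^2(M,\mathbb Z)$ be an integral lift of $w_2$ with $\zeta^2>b_2(M)$. Then every conformal class on $M$ satisfies $Y_{[g]}\leq4\pi\sqrt{2\zeta^2}$. If equality holds, then $(M,[g])$ is conformally diffeomorphic to $\CP$ with its Fubini-Study metric.
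\end{thm}

\begin{proof}[Proof of Theorem \ref{A}]
The Fubini-Study metric is Einstein, and hence is a Yamabe minimizer \cite{obata}. Its Yamabe constant is $12\sqrt2\pi$. So $Y(N)\geq12\sqrt2\pi$ in every case. Theorem \ref{B} tells us that $\Lambda>12\sqrt2\pi$, and repeated use of Theorem \ref{surg} gives $Y(M)\geq12\sqrt2\pi$.

Now orient $M$ so that its intersection form is $(+1)$. Modulo torsion, any integral lift of $w_2$ is an odd multiple of a generator. Adding an even multiple of that generator, we obtain a lift $\zeta$ with $\zeta^2=9$. Theorem \ref{upper} then gives both the opposite inequality and the description of the conformal classes that attain it.
\end{proof}

\begin{cor}\label{groups}
Suppose that a group $G$ has a presentation with $m$ generators and $\ell$ relators, and that the images of the relators in $\mathbb Z^m$ are linearly independent. Then there is a compact orientable 4-manifold $M$ with $\pi_1(M)\cong G$ and $Y(M)=12\sqrt2\pi$.
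\end{cor}
\begin{proof}
Perform $m$ 0-surgeries on $\CP$ to obtain $\CP\#m(S^1\times S^3)$. Then perform surgery on $\ell$ disjoint circles representing the relators. The result $M$ is orientable, with $\pi_1(M)\cong G$, $\chi(M)=3-2m+2\ell$ and $b_1(M)=m-\ell$. Hence $b_2(M)=\chi(M)-2+2b_1(M)=1$, and Theorem \ref{A} applies.
\end{proof}

The hypothesis holds for $\langle x\,|\,x^p\rangle$ with $p\geq1$, for a Wirtinger presentation of a knot group with its redundant relator deleted, and for the presentation given by a Heegaard splitting of a rational homology 3-sphere. In particular, infinitely many rational homology projective planes with finite fundamental group have the same Yamabe invariant as $\CP$.

\begin{proof}[Proof of Theorem \ref{C}]
The two framings of a circle in $S^4$ give, by surgery, the two orientable $S^2$-bundles over $S^2$. These are $S^2\times S^2$ and $\CP\#\CPb$. Since $Y(S^4)>\Lambda$, Theorem \ref{surg} shows that both have Yamabe invariant at least $\Lambda$. By Theorem \ref{B}, this exceeds $Y(\CP)$.
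\end{proof}

Blowing up does not change the Yamabe invariant of a K\"ahler surface of non-negative Kodaira dimension \cite{leb2}, whereas it lowers that of a Hopf surface \cite{GL}. Theorem \ref{C} shows that it can also raise the invariant, and that $Y$ is not a birational invariant of algebraic surfaces.

We have not determined the exact values of $Y(S^2\times S^2)$ and $Y(\CP\#\CPb)$; both lie in $[\Lambda,8\sqrt6\pi]$. The cases $k\geq2$ of LeBrun's conjecture are also left open. Surgery preserves the signature, so the manifolds $\CP\#k\CPb$ with $k\geq2$ cannot be reached from $S^4$ in this way.

\end{document}
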